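\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\newtheorem{maincoro}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{remark*}{Remark}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\tv}{d_{\mathrm{TV}}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\epsilon}{\varepsilon}

\title{Switching networks at the entropy bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
How small can a fixed network of switches be, if setting the switches by fair coins is to
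produce a nearly uniform permutation of $n$ items? Counting shows that about $\log_2 n!$
switches, and hence $2\log_2(n/e)$ layers, are needed. Czumaj achieved $O(n\log n)$ switches
in depth $O(\log^2 n)$, leaving open whether logarithmic depth is possible.

We show that counting gives the right answer. For large $n=2^k$ the least depth is exactly
$2k-2$, one less than that of the Bene\v{s} network, and it is attained with
$\log_2 n!+O(n^{5/6})$ switches. For general $n$ the least depth is $2\log_2 n+O(1)$.
We deduce that $\log_2 n!+o(n)$ switches suffice to route every permutation with at most
$n^{6/7}$ items misplaced.

A routing can be viewed as a factor of the network into cycles of logarithmic length, like
the cycle factors of Kahn, Lubetzky and Wormald. The proof is a second moment calculation whose main
ingredient is an estimate for Kostka numbers that holds for all shapes and loses only a
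subexponential factor.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{switching network} on $n$ wires is a sequence of matchings on $[n]$, called
\emph{layers}, whose edges are called \emph{switches}. Its \emph{depth} is the number of
layers and its \emph{size} is the number of switches. One item enters on each wire and the
layers act in turn: a switch that is on exchanges the items on its two wires, and a switch that
is off does nothing. Each setting of the switches thus \emph{realizes} a permutation in
$\cS_n$. We study the following question.
\begin{quote}
\emph{(Shuffling networks.)} What are the least depth and size of a network which, when its
switches are set by independent fair coins, realizes a nearly uniform permutation?
\end{quote}
Write $\lg$ for $\log_2$. A network of size $m$ realizes at most $2^m$ permutations, so it needs
$\lg n!-O(1)$ switches, an argument that goes back to Shannon~\cite{Shannon}. A layer has at
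most $n/2$ switches, so the depth is at least $2\lg(n/e)-o(1)$. We call this the
\emph{entropy bound}.

The best known candidate for a shallow shuffling network is the Thorp shuffle, which for
$n=2^k$ is an iterated butterfly; Morris~\cite{Morris} proved that depth $O(\log^3 n)$ suffices
for it. Polylogarithmic depth had been obtained for other networks by Czumaj, Kanarek,
Kuty{\l}owski and Lory\'s~\cite{CKKL}. Czumaj~\cite{Czumaj} showed that depth $O(\log n)$ is
enough to shuffle any $(1-\epsilon)n$ of the items, and that all of them can be shuffled in
depth $O(\log^2 n)$ with $O(n\log n)$ switches. This left open the existence of a network of
logarithmic depth that shuffles all the items. We know of no earlier upper bound, for depth or
for size, that matches the entropy bound even in its leading constant.

It is instructive to compare with \emph{permutation networks}, where one chooses the setting
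and asks that every permutation be realized. For $n=2^k$ the network of
Bene\v{s}~\cite{Benes} does this in depth $2k-1$, and Waksman~\cite{Waksman} reduced its size to
$n\lg n-n+1$, which exceeds $\lg n!$ by about $0.44n$ (see also~\cite[\S5.3.4]{Knuth}).
One might expect that giving up control of the switches has a price. Our main result shows
that a shuffling network can be both shallower and smaller than these networks.
Let $\tv(\cN)$ be the total variation distance between the uniform law on $\cS_n$ and the law
of the permutation that $\cN$ realizes under fair coins.

\begin{maintheorem}\label{thm:main}
For all large $n=2^k$ there is a network $\cN$ of depth $2k-2$ and size
$\lceil\lg n!+n^{5/6}\rceil$ with
\[
\tv(\cN)=O\Big(\sqrt{\tfrac{\log n}{n}}\Big)\,.
\]
On the other hand, $\tv(\cN)\to1$ for any networks of depth at most $2k-3$, and for any networks
of size $\lg n!-\omega(1)$.
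\end{maintheorem}

The network is a butterfly followed by $k-2$ random layers, the last of them only partly
filled. The layers are drawn once and then fixed. We in fact bound the larger quantity
\[
\chi^2(\cN)=n!\sum_{\pi\in\cS_n}\big(\mu_\cN(\pi)-\tfrac1{n!}\big)^2\ \geq\ 4\,\tv(\cN)^2\,,
\]
where $\mu_\cN$ is the law of the realized permutation, and this has the following consequence.

\begin{maincoro}\label{cor:cover}
The network of Theorem~\ref{thm:main} realizes all but an $O(\frac{\log n}n)$ fraction of
$\cS_n$. Followed by its mirror image, it gives every permutation probability
$(1+O(\frac{\log n}n))/n!$.
\end{maincoro}

For general $n$, an entirely random network comes within a bounded number of layers of the
entropy bound.

\begin{maintheorem}\label{thm:random}
Let $\cN$ consist of $D=O(\log n)$ independent uniform matchings of size $\lfloor n/2\rfloor$
on $[n]$, and suppose that $\theta:=n^22^{-D}\leq7$. Then
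\[
\E\,\chi^2(\cN)\leq(1+o(1))(e^\theta-1)\,.
\]
In particular, for fixed $0<\epsilon<1$ and large $n$, the least depth of a network with
$\tv\leq\epsilon$ lies between $2\lg n-3$ and $\lceil2\lg(n/\epsilon)\rceil$.
\end{maintheorem}

That the entropy bound may be sharp is suggested by the work of Kahn, Lubetzky and Wormald~\cite{KLW}. They proved that a
random cubic graph has a factor into cycles of a common logarithmic length as soon as the
expected number of such factors is large, which determines the critical length up to two
values. To see the connection, fix $\pi\in\cS_n$ and join output $\pi(a)$ of a network back to
input $a$, for every $a$. A setting that realizes $\pi$ is then a partition of the wires into
$n$ cycles, each passing once through all the layers. The entropy bound is the first moment
threshold for these cycle factors.

The second moment meets the two obstacles that it meets in~\cite{KLW}. First, after sorting
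pairs of factors by their overlap, one needs the probability that the pieces close up
correctly, and there is no room for a loss of the form $c^n$. In~\cite{KLW} this probability
comes from a renewal estimate. Here it is a character sum, which we control by an estimate for
Kostka numbers (Theorem~\ref{thm:eigen}). Second, at the threshold the second moment of the
random network is too large by a constant factor, and the fluctuation of a cycle count is to
blame (Remark~\ref{rem:cycles}). In~\cite{KLW} one conditions on cycle counts. We are free to
design the network, and the role of the butterfly is to make the offending count deterministic.

Second moments of random subproducts in a group go back to Erd\H{o}s and R\'enyi~\cite{ER}, and
the use of characters for shuffles to Diaconis and Shahshahani~\cite{DS}. Closest to our
calculation is the work of Bernstein~\cite{Bernstein} on the Markov chain in which a fresh
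matching is drawn at every step and averaged over. She placed its mixing time between about
$\lg n$ and $\log_{4/3}n$. The numbers $\psi_\lambda$ below are the eigenvalues of that chain,
and by Lemma~\ref{lem:identity} an $L^2$ bound for it at time $t$ yields a fixed network of depth
$2t$. Her estimates thus already lead to some logarithmic depth, a consequence that we have not
seen noted. The sharp depth and size require the estimates proved here.

\subsection{Application to worst-case routing}
Corollary~\ref{cor:cover} concerns most permutations. If a few items may be misplaced, the
entropy bound can be met for all of them, and for all $n$.

\begin{maintheorem}\label{thm:worst}
For all large $n$ there is a network of size $\lg n!+O(n^{17/18})$ which, for every
$\pi\in\cS_n$, realizes a permutation that agrees with $\pi$ on all but $n^{6/7}$ items. Any
network with this property has size at least $\lg n!-n^{6/7}\lg n$.
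\end{maintheorem}

\begin{remark*}
Omitting $n^{6/7}$ wires from Waksman's network saves only $o(n)$ switches, so
Theorem~\ref{thm:worst} improves on that construction by a linear term. We do not settle whether
$\lg n!+o(n)$ switches can realize every permutation exactly. Nor do we find the exact optimal
depth when $n$ is not a power of two.
\end{remark*}

\subsection{Notation and organization}
We write $\log$ for the natural logarithm, $(n)_j$ for the falling factorial and $\|\cdot\|$ for
the Hilbert--Schmidt norm, and assume throughout that $n$ is large. For a partition
$\lambda\vdash n$, let $\rho_\lambda$ be the corresponding irreducible unitary representation of
$\cS_n$ and $f_\lambda$ its dimension. The Kostka number $K_{\lambda,\kappa}$ counts semistandard
tableaux of shape $\lambda$ and content $\kappa$. It does not depend on the order of the entries
of $\kappa$, and is at most $f_\lambda$. By Young's rule it is the multiplicity of
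$\rho_\lambda$ in the permutation representation on the cosets of the Young subgroup
$\cS_\kappa$, and also the dimension of the space of $\cS_\kappa$-invariant vectors of
$\rho_\lambda$. For these and the other standard facts that we use, see~\cite{Diaconis,Sagan}.

In \S\ref{sec:eigen} we estimate the eigenvalues of a random layer, and in \S\ref{sec:second} we
turn these estimates into a general second moment bound. Theorems~\ref{thm:main}
and~\ref{thm:random} and Corollary~\ref{cor:cover} are derived in \S\ref{sec:networks}, and
Theorem~\ref{thm:worst} in \S\ref{sec:worst}.

\section{Eigenvalues of a random layer}\label{sec:eigen}

For $\lambda\vdash n$ and $0\leq b\leq n/2$, put
\[
\psi_\lambda(b)=K_{\lambda,(2^b,1^{n-2b})}/f_\lambda\in[0,1]\,.
\]
Set $L=n^{4/5}$, and call a row of $\lambda$ \emph{long} if it has more than $L$ cells. Let
$R\leq n/L$ be the number of long rows, let $\nu$ be the partition formed by the remaining rows,
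and define
\begin{equation}\label{eq:defs}
N=|\nu|\,,\qquad s=\sum_{i\leq R}(\lambda_i/n)^2\,,\qquad
Q=\frac{n!}{\lambda_1!\cdots\lambda_R!\,N!}\,.
\end{equation}

\begin{theorem}\label{thm:eigen}
The following hold with absolute implicit constants.
\begin{enumerate}[(a)]
\item If $j=n-\lambda_1$ satisfies $1\leq j\leq n/\lg n$, then
$\psi_\lambda(\lfloor n/2\rfloor)\leq2^{-j}e^{O(j^2/n)}$.
\item For all $\lambda\vdash n$ and $b\leq n/2$,
\[
\psi_\lambda(b)\leq e^{O(L\log n)}\Big(\frac{1+s}2\Big)^b\,.
\]
\end{enumerate}
\end{theorem}

The main factor in (b) is the one suggested by Thoma's characters of the infinite symmetric
group~\cite{Thoma}. What matters for us is that the bound holds for every shape, with $b$ linear
in $n$.

\subsection{Short rows and long rows}
We first treat shapes without long rows, removing one switch at a time.

\begin{lemma}\label{lem:short}
If $\nu\vdash N\leq n$ has no row longer than $L$, and $b\leq N/2$, then
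$\psi_\nu(b)\leq2^{-b}(en)^L$.
\end{lemma}

\begin{proof}
Suppose that $b\geq1$. By Frobenius' formula, the character of a transposition in $\rho_\nu$,
divided by $f_\nu$, is
\[
r_\nu=\binom N2^{-1}\sum_{(i,j)\in\nu}(j-i)\leq\binom N2^{-1}\sum_i\binom{\nu_i}2
\leq\frac L{N-1}\,,
\]
and $\psi_\nu(1)=(1+r_\nu)/2$. Order the content so that the largest letter occurs twice, and
delete this letter. This gives
$f_\nu\psi_\nu(b)=\sum_\kappa f_\kappa\psi_\kappa(b-1)$, where $\kappa$ runs over the shapes for
which $\nu/\kappa$ is a horizontal strip of size two. The case $b=1$ reads
$\sum_\kappa f_\kappa=f_\nu(1+r_\nu)/2$. Hence
\[
\psi_\nu(b)\leq\frac12\Big(1+\frac L{N-1}\Big)\max_\kappa\psi_\kappa(b-1)\,.
\]
No $\kappa$ has a row longer than $L$, so by induction
$\psi_\nu(b)\leq2^{-b}\exp\big(L\sum_{i<b}\frac1{N-1-2i}\big)$. The sum is at most $1+\log n$.
\end{proof}

\begin{lemma}\label{lem:hook}
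With the notation of~\eqref{eq:defs}, we have
$(en)^{-(n/L)^2}Qf_\nu\leq f_\lambda\leq Qf_\nu$.
\end{lemma}

\begin{proof}
Let $\ell_{ij}$ be the number of cells of $\lambda$ below the cell $(i,j)$. Cells of $\nu$ have
the same hooks in $\nu$ as in $\lambda$, so the hook length formula gives
\begin{equation}\label{eq:hook}
f_\lambda=Qf_\nu\prod_{i\leq R}\ \prod_{j\leq\lambda_i}
\Big(1+\frac{\ell_{ij}}{\lambda_i-j+1}\Big)^{-1}\,.
\end{equation}
The upper bound follows. For fixed $i$, the numbers $\ell_{ij}$ are nonincreasing in $j$ with sum
at most $n$, while $1/(\lambda_i-j+1)$ is increasing. By Chebyshev's sum inequality,
$\sum_j\ell_{ij}/(\lambda_i-j+1)\leq n(1+\log n)/\lambda_i$. As $\lambda_i>L$ and $R\leq n/L$,
this gives the lower bound.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:eigen}}
For (a), let $\kappa\vdash j$ be $\lambda$ without its first row, and let
$b=\lfloor n/2\rfloor$. A tableau of shape $\lambda$ and content $(2^b,1^{n-2b})$ is determined
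by its part in $\kappa$. The content of this part is a multiset of size $j$ from $n-b$ letters,
and each content admits at most $f_\kappa$ fillings. Thus
\[
K_{\lambda,(2^b,1^{n-2b})}\leq\binom{n-b+j-1}jf_\kappa\leq\frac{(n/2+j)^j}{j!}f_\kappa\,.
\]
Now use~\eqref{eq:hook} with only the first row removed. The numbers $\ell_{1i}$ sum to $j$ and
vanish for $i>j$, so
\[
f_\lambda\geq\binom njf_\kappa\,e^{-j/(n-2j)}\geq\frac{(n-j)^j}{j!}f_\kappa\,e^{-j/(n-2j)}\,.
\]
Dividing gives (a).

For (b), identify the $n$ entries of the content with $[n]$, the repeated letters being the pairs
$\{2i-1,2i\}$ for $i\leq b$. Consider the $Q$ colorings $c$ of $[n]$ with colors $0,1,\ldots,R$
and class sizes $N,\lambda_1,\ldots,\lambda_R$. Let $b_0(c)$ count the pairs with both elements
colored $0$, let $b_+(c)$ count the other monochromatic pairs, and let $b_\times(c)$ count the
pairs with two colors. These three numbers sum to $b$.

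Given a tableau of shape $\lambda$, give color $i$ to the entries of the long row $i$, and color
$0$ to the entries of $\nu$. This defines a coloring up to exchanges within pairs, that is, a
class of $2^{b_\times}$ colorings. The class determines the long rows, and leaves at most
$f_\nu\psi_\nu(b_0)$ choices for the rest of the tableau. By Lemma~\ref{lem:short},
\begin{equation}\label{eq:color}
K_{\lambda,(2^b,1^{n-2b})}\leq\sum_c2^{-b_\times(c)}f_\nu\psi_\nu(b_0(c))
\leq f_\nu(en)^L\,2^{-b}\sum_c2^{b_+(c)}\,.
\end{equation}
To bound the last sum, color the elements of $[n]$ independently with probabilities
$N/n,\lambda_1/n,\ldots,\lambda_R/n$. Then $\E\,2^{b_+}=(1+s)^b$. There are at most $(n+1)^R$
possible vectors of class sizes, and $(N,\lambda_1,\ldots,\lambda_R)$ is a most likely one.
Conditioned on this vector, the coloring is uniform among our $Q$ colorings. Therefore
$\sum_c2^{b_+(c)}\leq Q(n+1)^R(1+s)^b$. Substitute this in~\eqref{eq:color} and divide by the
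lower bound of Lemma~\ref{lem:hook}. Since $R\leq(n/L)^2\leq L$, we obtain (b). \qed

\section{Second moment analysis of switching networks}\label{sec:second}

Let $\cN_0$ be a fixed network, possibly empty, and write $\mu=\mu_{\cN_0}$. Form $\cN$ by
appending independent \emph{random layers}, where the $i$-th is a uniform matching of a prescribed
size $b_i$. Set
\[
\hat\mu(\lambda)=\sum_\pi\mu(\pi)\rho_\lambda(\pi)\,,\qquad
w_\lambda=f_\lambda\|\hat\mu(\lambda)\|^2\,,\qquad
W_j=\sum_{\lambda\,:\,\lambda_1=n-j}w_\lambda\,.
\]
Throughout, $\sigma$ and $\sigma'$ are independent samples from $\mu$. We say that they
\emph{agree} on $J\subset[n]$ if $\sigma(a)=\sigma'(a)$ for all $a\in J$. The goal of this
section is the following bound.

\begin{theorem}\label{thm:second}
Let $n^{-1/2}\leq\gamma\leq1$, and suppose that
\begin{equation}\label{eq:agree}
\P(\sigma,\sigma'\text{ agree on }J)\leq\gamma^{|J|}\qquad\text{for every }J\subset[n]\,.
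\end{equation}
Suppose that there are $O(\log n)$ random layers, that $D$ of them have size
$\lfloor n/2\rfloor$, and that $\sum_ib_i\geq\lg(n!\gamma^n)+n^{5/6}$. Then
\[
\E\,\chi^2(\cN)\leq\sum_{1\leq j\leq n/\lg n}W_j\,2^{-jD}e^{O(j^2\log n/n)}
+e^{-\Omega(n^{5/6})}\,.
\]
\end{theorem}

\subsection{Summing over overlaps}
Up to normalization, $1+\chi^2(\cN)$ counts the pairs of settings that realize the same
permutation. The overlap of a pair is recorded by the set of switches on which the two settings
differ. In a layer of size $b$, the average of the normalized character of $\rho_\lambda$ over
these $2^b$ sets is $\psi_\lambda(b)$, and the whole sum factorizes.

\begin{lemma}\label{lem:identity}
We have $\E\,\chi^2(\cN)=\sum_{\lambda\neq(n)}w_\lambda\prod_i\psi_\lambda(b_i)$.
\end{lemma}

\begin{proof}
By Plancherel's formula,
$\chi^2(\cN)=\sum_{\lambda\neq(n)}f_\lambda\|\hat\mu_\cN(\lambda)\|^2$. Under fair coins, a layer
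of size $b$ applies a uniform element of a conjugate of $\cS_{(2^b,1^{n-2b})}$. It therefore
multiplies the transform at $\lambda$ on the left by an orthogonal projection $\Pi$ of rank
$f_\lambda\psi_\lambda(b)$. When the layer is random, $\E\,\Pi$ commutes with $\rho_\lambda$, so it
equals $\psi_\lambda(b)I$ by Schur's lemma. Thus
$\E\|\Pi A\|^2=\tr(A^*(\E\,\Pi)A)=\psi_\lambda(b)\|A\|^2$ for any fixed matrix $A$. Apply this to
each layer in turn.
\end{proof}

\subsection{Weights of the initial network}
Let $F_j$ be the expected number of ordered $j$-tuples of distinct items on which $\sigma$ and
$\sigma'$ agree.

\begin{lemma}\label{lem:weights}
\begin{enumerate}[(a)]
\item For $1\leq j\leq n/2$ we have $W_j\leq\binom nj(F_j-1)$.
\item If~\eqref{eq:agree} holds and $B=n!\gamma^n$, then $w_\lambda\leq Q^2B^{N/n}$ for every
$\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cS_n$ act on a finite set $X$, and let $m_\lambda$ be the multiplicity of $\rho_\lambda$ in
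the resulting representation. Computing the squared norm of the transform of $\mu$ in this
representation in two ways gives
\begin{equation}\label{eq:module}
\sum_\lambda m_\lambda\|\hat\mu(\lambda)\|^2=\sum_{x,y\in X}\P(\sigma x=y)^2
=\sum_{x\in X}\P(\sigma x=\sigma'x)\,.
\end{equation}

For (a), let $X$ be the set of ordered $j$-tuples of distinct items, so that the right side
is $F_j$. The trivial representation contributes $1$ to the left side. If $\lambda=(n-j,\kappa)$,
then $m_\lambda=K_{\lambda,(n-j,1^j)}\geq f_\kappa$, and $f_\lambda\leq\binom njf_\kappa$. This
proves (a).

For (b), let $X$ be the set of ways to give $N$ items distinct labels and to split the others into
labeled classes of sizes $\lambda_1,\ldots,\lambda_R$. Then $|X|=Q\,N!$ and
$m_\lambda=K_{\lambda,(\lambda_1,\ldots,\lambda_R,1^N)}\geq f_\nu$. If $\sigma x=\sigma'x$, then
$\sigma$ and $\sigma'$ agree on the $N$ individually labeled items. Hence~\eqref{eq:module} gives
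$f_\nu\|\hat\mu(\lambda)\|^2\leq Q\,N!\gamma^N$. Finally, $f_\lambda\leq Qf_\nu$ by
Lemma~\ref{lem:hook}, and $N!\leq(n!)^{N/n}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:second}}
Let $T_\lambda$ be the term of $\lambda$ in Lemma~\ref{lem:identity}. For shapes with
$n-\lambda_1\leq n/\lg n$, apply Theorem~\ref{thm:eigen}(a) to the $D$ layers of size
$\lfloor n/2\rfloor$, and $\psi_\lambda\leq1$ to the others. This produces the sum in the
statement. There are $e^{O(\sqrt n)}$ partitions of $n$, so it remains to prove that
\begin{equation}\label{eq:goal}
T_\lambda\leq e^{-\Omega(n^{5/6})}\qquad\text{whenever}\quad a:=\lambda_1/n<1-1/\lg n\,.
\end{equation}

Put $\Delta=n^{5/6}$ and $B=n!\gamma^n$, and note that $B\geq n^{n/2}e^{-n}$. We have $s\leq1$ and
$\sum_ib_i\geq\lg B+\Delta$. Since $L\log^2n=o(\Delta)$, Theorem~\ref{thm:eigen}(b) and
Lemma~\ref{lem:weights}(b) give
\begin{equation}\label{eq:term}
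T_\lambda\leq e^{o(\Delta)}\,Q^2\,B^{\,N/n-1+\lg(1+s)}\Big(\frac{1+s}2\Big)^{\Delta}\,.
\end{equation}
Call a long row \emph{giant} if it has at least $n/100$ cells. Let $xn$ be the total length of the
giant rows, and $yn$ that of the other long rows. Then $N/n=1-x-y$ and $s\leq ax+y/100$, so
\[
\lg(1+s)\leq\lg(1+ax)+0.02y\,.
\]
Write $Q=Q_1Q_2$, where $Q_1$ counts the choices of the classes for the giant rows, and $Q_2$ counts
the subsequent choices for the other long rows. Then~\eqref{eq:term} becomes
\begin{equation}\label{eq:three}
T_\lambda\leq e^{o(\Delta)}\Big[Q_1^2B^{-(x-\lg(1+ax))}\Big]\Big[Q_2^2B^{-0.98y}\Big]
\Big(\frac{1+s}2\Big)^{\Delta}\,.
\end{equation}
For a long row, $\binom n{\lambda_i}\leq(en^{1/5})^{\lambda_i}$. Hence $Q_2\leq(en^{1/5})^{yn}$,
and the second bracket is at most $(e^3n^{0.4-0.49})^{yn}\leq1$.

If there is no giant row, then the first bracket equals $1$ and $s\leq1/100$. The last factor
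in~\eqref{eq:three} then gives~\eqref{eq:goal}.

Otherwise $x\geq a\geq1/100$. The function $u\mapsto u-\lg(1+au)$ is increasing for $u\geq a$, since
$a/(1+a^2)\leq\frac12<\log2$. Thus $x-\lg(1+ax)\geq g(a)$, where $g(a)=a-\lg(1+a^2)$. The function
$g$ is concave on $[0,1]$, with $g(1)=0$ and $c:=g(1/100)>0$, so $g(a)\geq c(1-a)$. There are at
most $100$ giant rows and $1-a>1/\lg n$, whence
\[
Q_1\leq\binom n{n-\lambda_1}100^{\,n-\lambda_1}\leq(100e\lg n)^{(1-a)n}\,.
\]
The first bracket in~\eqref{eq:three} is therefore at most
\[
\exp\Big((1-a)n\big(O(\log\log n)-\tfrac c2\log n\big)\Big)\leq e^{-\Omega(n)}\,.
\]
The last factor is at most $1$, so~\eqref{eq:goal} holds in this case too. \qed

\section{Random networks and the butterfly}\label{sec:networks}

\subsection{Random networks}
We prove Theorem~\ref{thm:random} in a form that allows a partly filled layer, which will be
needed in \S\ref{sec:worst}.

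\begin{lemma}\label{lem:random}
Let $\cN$ consist of $O(\log n)$ random layers with at least $\lg n!+n^{5/6}$ switches in total.
Suppose that $D$ of the layers have size $\lfloor n/2\rfloor$, and that
$\theta=n^22^{-D}\leq16$. Then $\E\,\chi^2(\cN)\leq(1+o(1))(e^\theta-1)$.
\end{lemma}

\begin{proof}
Take $\cN_0$ empty and $\gamma=1$. Then $w_\lambda=f_\lambda^2$, so
\[
W_j\leq\binom nj^2\sum_{\kappa\vdash j}f_\kappa^2=\binom nj^2j!\leq\frac{n^{2j}}{j!}\,.
\]
For $j\leq n/\lg n$ we have $e^{O(j^2\log n/n)}\leq1+\frac{j^2\log n}ne^{O(j)}$. Thus
Theorem~\ref{thm:second} gives
\[
\E\,\chi^2(\cN)\leq\sum_{j\geq1}\frac{\theta^j}{j!}\Big(1+\frac{j^2\log n}ne^{O(j)}\Big)
+e^{-\Omega(n^{5/6})}
=e^\theta-1+O\Big(\frac{\theta\log n}n\Big)+e^{-\Omega(n^{5/6})}\,.
\]
Both error terms are $o(\theta)$, since $\theta\geq n^{-O(1)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:random}]
As $7<e^2$, the hypothesis $\theta\leq7$ implies that
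$D\lfloor n/2\rfloor\geq\lg n!+\Omega(n)$, so Lemma~\ref{lem:random} applies. For
$D=\lceil2\lg(n/\epsilon)\rceil$ we have $\theta\leq\epsilon^2$ and $e^\theta-1\leq2\epsilon^2$.
Some network of this depth therefore has $\chi^2\leq4\epsilon^2$, and so $\tv\leq\epsilon$.

For the lower bound, every network of size $m$ satisfies
\begin{equation}\label{eq:count}
\tv(\cN)\geq1-2^m/n!\,.
\end{equation}
If the depth is at most $2\lg n-3$, then $m\leq n\lg n-\frac32n\leq\lg n!-0.05n$, and so
$\tv(\cN)\to1$.
\end{proof}

\begin{remark}\label{rem:cycles}
The excess in Theorem~\ref{thm:random} is not an artifact of the proof. The shape
$\lambda=(n-1,1)$ has $f_\lambda=n-1$ and
$\psi_\lambda(\lfloor n/2\rfloor)=(\lceil n/2\rceil-1)/(n-1)$, so it contributes
$(1+o(1))\theta$ to $\E\,\chi^2$. To interpret this term, let $n$ be even, and let $P(a,a')$ be
the probability that item $a$ leaves on wire $a'$. Close up the network along $\pi$ as in the
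introduction. The number of cycles that pass once through the layers is then
$Z=2^D\sum_aP(a,\pi(a))$. For a fixed network and uniform $\pi$, the variance of $2^{-D}Z$ is
$(\|P\|^2-1)/(n-1)$, while the contribution of $\lambda$ to $\chi^2$ is $(n-1)(\|P\|^2-1)$. So this
contribution is a rescaled variance of the cycle count $Z$. If the network begins with a butterfly,
then $P\equiv1/n$ and $Z$ is constant.
\end{remark}

\subsection{The butterfly}
Let $n=2^k$ and label the wires by $\{0,1\}^k$. The \emph{butterfly} has $k$ layers, the $i$-th of
which joins the wires that differ only in coordinate $i$. The first part of the next lemma is the
familiar unique path property, and the second is a version of the edge-isoperimetric inequality for
the cube.

\begin{lemma}\label{lem:butterfly}
If $\cN_0$ is the butterfly, then~\eqref{eq:agree} holds with $\gamma=n^{-1/2}$. Moreover, for
every $j\geq1$,
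\[
F_j-1\leq j^{2+j/2}\,k/n\,.
\]
\end{lemma}

\begin{proof}
An item that travels from wire $a$ to wire $a'$ is on the wire
$(a'_1,\ldots,a'_i,a_{i+1},\ldots,a_k)$ after layer $i$. Its path is thus determined by its
endpoints. Fix the setting that gives $\sigma$. For a set $J$ of $j$ items, let $e(J)$ be the number
of switches at which two items of $J$ meet. These items visit $jk-e(J)$ switches in all, and
$\sigma'$ agrees with $\sigma$ on $J$ exactly when the two settings coincide on those switches. So
agreement has conditional probability $n^{-j}2^{e(J)}$. Since $e(J)\leq jk/2$, this
proves~\eqref{eq:agree}.

We claim that $e(J)\leq\frac j2\lg j$. After the first layer, the network splits into two
butterflies of order $k-1$. Suppose that they receive $j_0$ and $j_1$ items of $J$. Each meeting in
the first layer sends one item to each of them, so by induction
\[
e(J)\leq\min(j_0,j_1)+\tfrac{j_0}2\lg j_0+\tfrac{j_1}2\lg j_1\leq\tfrac j2\lg j\,.
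\]
The last step holds because the binary entropy of $p$ is at least $2\min(p,1-p)$.

At most $nk$ ordered pairs of items meet, so at most $\binom j2nk\cdot n^{j-2}$ ordered $j$-tuples
have $e(J)>0$. Summing $n^{-j}2^{e(J)}$ over all tuples gives
$F_j\leq(n)_j/n^j+j^{j/2}\binom j2k/n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The lower bounds follow from~\eqref{eq:count}, as above. For the construction, append to the
butterfly
\[
m=\lceil\lg n!+n^{5/6}\rceil-nk/2=\big(k-2\lg e+o(1)\big)\,n/2
\]
switches in random layers, filling every layer but the last. As $2<2\lg e<3$, there are $D=k-3$
full random layers and one more. The resulting network $\cN$ has depth $2k-2$ and the required size.

With $\gamma=n^{-1/2}$ we have $m\geq\lg(n!\gamma^n)+n^{5/6}$, so Theorem~\ref{thm:second} applies.
Here $2^{-D}=8/n$, and $j^2\log n/n=O(j)$ in the range of summation.
Lemmas~\ref{lem:weights}(a) and~\ref{lem:butterfly} now give
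\begin{equation}\label{eq:final}
\E\,\chi^2(\cN)\leq\frac kn\sum_{j\geq1}\frac{j^{2+j/2}e^{O(j)}}{j!}+e^{-\Omega(n^{5/6})}
=O\Big(\frac{\log n}n\Big)\,.
\end{equation}
Any choice of the layers for which $\chi^2(\cN)$ is at most its mean is as required.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cover}]
By~\eqref{eq:final}, our network has $\chi^2=O(\frac{\log n}n)$. Each permutation that is not
realized contributes $1/n!$ to $\chi^2$, which gives the first assertion. The network followed by its
mirror image realizes $\pi$ with probability
\[
\sum_\tau\mu_\cN(\tau)\mu_\cN(\tau\pi)=\frac1{n!}
+\sum_\tau\big(\mu_\cN(\tau)-\tfrac1{n!}\big)\big(\mu_\cN(\tau\pi)-\tfrac1{n!}\big)\,.
\]
By Cauchy--Schwarz, the last sum is at most $\chi^2(\cN)/n!$ in absolute value.
\end{proof}

\section{Worst-case routing via random blocks}\label{sec:worst}

We now prove Theorem~\ref{thm:worst}. The outer layers of the Bene\v{s} network reduce an arbitrary
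permutation to many small ones and waste very few switches. We route the small permutations through
differently wired copies of a random network. A symmetry of the outer layers ensures that no
permutation is bad for many copies.

Let $\dist$ denote Hamming distance between permutations. It is convenient to allow fixed rewirings
between layers. They can all be moved to the end of the network by relabeling the later switches.
Deleting the resulting final rewiring does not affect the property in Theorem~\ref{thm:worst}, since
that property concerns every $\pi$.

\begin{lemma}\label{lem:block}
For large $t$ and any $G\geq t^2$, there are $G$ networks on $t$ wires (with rewirings), each of size
$\lceil\lg t!+t^{5/6}\rceil$, whose sets $\cA_1,\ldots,\cA_G$ of realized permutations satisfy
\[
\frac1G\sum_{u=1}^G\dist(\tau,\cA_u)=O\big(\sqrt{t\log t}\,\big)
\qquad\text{for every }\tau\in\cS_t\,.
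\]
\end{lemma}

\begin{proof}
Place $\lceil\lg t!+t^{5/6}\rceil$ switches in random layers, filling every layer but the last. At
least $2\lg t-4$ layers are full, so by Lemma~\ref{lem:random} some such network has $\chi^2=O(1)$.
By Cauchy--Schwarz, its set $\cA$ of realized permutations has density at least
$1/(1+\chi^2)=\Omega(1)$ in $\cS_t$.

Maurey's inequality~\cite{Maurey} states that a function $H$ on $\cS_t$ that is $1$-Lipschitz for
$\dist$ satisfies $\P(|H-\E H|\geq z)\leq2e^{-z^2/(Ct)}$ under the uniform measure, for an absolute
constant $C$. Take $H=\dist(\cdot,\cA)$. Since $\P(H=0)=\Omega(1)$, it follows that
$\E H=O(\sqrt t)$.

Let $\cA_u=g_u\cA$, for independent uniform rewirings $g_1,\ldots,g_G\in\cS_t$. For fixed $\tau$, the
variables $\dist(\tau,\cA_u)=H(g_u^{-1}\tau)$ are independent, lie in $[0,t]$, and have mean $\E H$.
By Hoeffding's inequality, their average exceeds $\E H+\sqrt{t\log t}$ with probability at most
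$\exp(-2G\log t/t)\leq t^{-2t}$. A union bound over the $t!$ choices of $\tau$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:worst}]
At most $n^r$ permutations lie within distance $r$ of a given one, which proves the lower bound.

For the construction, choose $G=2^h$ in $[n^{2/3},2n^{2/3})$, and put $t=\lfloor n/G\rfloor$ and
$n'=Gt$. Then $G\geq t^2$ and $n-n'<G$. We use only $n'$ of the wires. Every $\pi\in\cS_n$ is within
distance $2G$ of a permutation that fixes the unused wires, so it suffices to treat $\pi\in\cS_{n'}$.

Label the wires by $(u,p)\in\{0,1\}^h\times[t]$. The network begins with $h$ layers, the $i$-th of
which joins the wires that differ only in $u_i$. It then applies the networks of
Lemma~\ref{lem:block}, indexed by $u\in\{0,1\}^h$, to the blocks $\{u\}\times[t]$. It ends with the
first $h$ layers in reverse order. By Stirling's formula,
$\lg n'!\geq hn'+G\lg t!-O(G\log t)$. The size of the network is therefore
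\[
hn'+G\lceil\lg t!+t^{5/6}\rceil\leq\lg n!+O(Gt^{5/6})=\lg n!+O(n^{17/18})\,.
\]

Fix $\pi\in\cS_{n'}$. We recall the routing argument of Bene\v{s}~\cite{Benes}. View each item as an
edge joining its switch in the first layer to its switch in the last layer. This gives a $2$-regular
bipartite multigraph, and a proper $2$-coloring of its edges assigns each item to the half $u_1=0$ or
$u_1=1$ without conflicts. Repeating the argument in each half, we obtain
\[
\pi=\beta_2\circ\Big(\bigoplus_u\tau_u\Big)\circ\beta_1\,,
\]
where $\beta_1$ and $\beta_2$ are realized by the first and the last $h$ layers, and
$\tau_u\in\cS_t$ acts on block $u$.

For $z\in\{0,1\}^h$, let $\xi_z$ be the involution $(u,p)\mapsto(u+z,p)$, with addition modulo $2$.
If $z$ is the $i$-th unit vector, then $\xi_z\beta_1$ is realized by the first $h$ layers: reverse
every switch of layer $i$, and translate the settings of the later layers by $z$. Hence
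$\xi_z\beta_1$ is realized for every $z$, and by symmetry so is $\beta_2\xi_z$. Also
\[
\pi=(\beta_2\xi_z)\circ\Big(\bigoplus_u\tau_{u+z}\Big)\circ(\xi_z\beta_1)\,.
\]
Replacing each $\tau_{u+z}$ by a nearest element of $\cA_u$ yields a realized permutation at distance
$\sum_u\dist(\tau_{u+z},\cA_u)$ from $\pi$. By Lemma~\ref{lem:block}, the average of this distance
over $z$ is
\[
\sum_v\frac1G\sum_u\dist(\tau_v,\cA_u)=O\big(G\sqrt{t\log t}\,\big)
=O\big(n^{5/6}\sqrt{\log n}\,\big)\,.
\]
Some $z$ does at least as well as the average. Including the $2G$ items lost at the start, fewer than
$n^{6/7}$ items are misplaced.
\end{proof}

\end{document}
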